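\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\ma}{\mathfrak{a}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hor}{{\mathrm{h}}}
\newcommand{\ver}{{\mathrm{v}}}
\newcommand{\ov}{\overline}

\begin{document}

\title[Deformations of symmetric spaces]{Deformations of symmetric spaces with nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact simply connected symmetric space of rank at least two, none of whose factors has a root system of type $C$ or $BC$. Every simply connected compact simple Lie group other than $Sp(n)$ is an example. We prove that no real analytic deformation of the symmetric metric has positive sectional curvature, and that no smooth deformation makes the curvature positive to finite order. The deformations are not assumed to have any symmetry.
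\end{abstract}
\maketitle

Let $(M,g_0)$ be a compact symmetric space of rank $r\geq 2$. Its sectional curvature is nonnegative and vanishes along the maximal flats. The generalized Hopf conjecture predicted that $M$ has no metric of positive curvature; see~\cite{Z}. Its deformation version asks whether $g_0$ itself can be deformed to positive curvature.

Totally geodesic flat tori rule out a gain at first order~\cite{Strake}, but higher orders are much harder to control. For product metrics without Killing fields, Bourguignon, Deschamps and Sentenac excluded analytic deformations to positive curvature~\cite{BDS}. Killing fields change the picture, because Cheeger deformations~\cite{Cheeger} keep the curvature nonnegative and make most flat planes positively curved at third order. Left-invariant deformations were studied by Huizenga and Tapp~\cite{HT}, and homogeneous ones by Schwachh\"ofer and Tapp~\cite{ST}. The only compact connected nonabelian Lie groups with left-invariant metrics of positive curvature are $SU(2)$ and $SO(3)$, by Wallach~\cite{Wallach}.

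Recent work shows that deformations without symmetry can achieve more. Brendle and Hung obtained positive curvature on $S^2\times S^2$ from a third order perturbation of a Cheeger deformation~\cite{BH}. Guo, Fang and Lu treated $S^2\times S^3$ and $S^3\times S^3$ in~\cite{GFL1},\cite{GFL2}. Burago and Qiu showed that the symmetric metric on $S^2\times S^2$ is a smooth limit of positively curved metrics~\cite{BQ}. One might therefore expect a sufficiently elaborate power series to succeed on every symmetric space. We show that on a large class of them it fails at every order.

Let $\ma$ be the tangent space of a maximal flat and $\Lambda\subset\ma$ its unit lattice, so that the flat is $T=\ma/\Lambda$. We normalize the restricted roots $\alpha$ so that the Jacobi operator of $H\in\ma$ has the eigenvalue $\alpha(H)^2$ on the root space $\mm_\alpha$. Then $\alpha(\Lambda)\subset\pi\Z$. Our hypothesis is:
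\begin{equation}\tag{$*$}\label{star}
\text{every restricted root takes the value $\pi$ on $\Lambda$.}
\end{equation}
If $M$ is simply connected, this says that no irreducible factor has a root system of type $C_n$ or $BC_n$, $n\geq1$. The admissible factors are therefore:
\begin{enumerate}
\item the groups $SU(n)$ for $n\geq 3$, $Spin(n)$ for $n\geq 7$, $G_2$, $F_4$, $E_6$, $E_7$, $E_8$;
\item $SU(n)/SO(n)$ and $SU(2n)/Sp(n)$ for $n\geq 3$;
\item the Grassmannians $SO(p+q)/(SO(p)\times SO(q))$ for $p,q\geq 3$;
\item the exceptional spaces $EI$, $EII$, $EIV$, $EV$, $EVI$, $EVIII$, $EIX$, $FI$, $G$.
\end{enumerate}
Among the spaces which are not simply connected, \eqref{star} holds for example for every $SO(n)$, $n\geq4$.

Write $R_v=R(\cdot,v)v$ for the Jacobi operator. Our main result is:

\begin{theorem}\label{deform}
Let $(M,g_0)$ be a compact symmetric space of rank $r\geq2$ which satisfies~\eqref{star}.
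\begin{enumerate}
\item If $g_s$, $s\in\R^d$, is a family of metrics through $g_0$ which is real analytic on $\R^d\times M$, then no $g_s$ with $s$ near $0$ has positive curvature. In fact, if such a $g_s$ has nonnegative curvature, then it has a unit vector $v$ with $\dim\ker R_v\geq r$.
\item If $g_t$ is a smooth path of metrics through $g_0$, then for every $N$ there is a constant $C$ with $\min\sec(g_t)\leq C|t|^N$ for all small $t$.
\end{enumerate}
\end{theorem}

Part 1 settles the analytic deformation version of the generalized Hopf conjecture for these spaces. As far as we know, it is new already for $SU(3)$ and for the Wu manifold $SU(3)/SO(3)$. Both parts follow from an estimate for individual metrics:

\begin{theorem}\label{main}
Let $(M,g_0)$ be as above. For every $N$ there are $k$ and $C$ with the following property. Every metric $g$ with nonnegative curvature and $\|g-g_0\|_{C^k}\leq 1/C$ has a unit vector $v$ for which the $r$ smallest eigenvalues of $R_v$ are at most $C\,\|g-g_0\|_{C^k}^N$.
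\end{theorem}

These theorems do not exclude positively curved metrics far from $g_0$, nor nearby ones whose least curvature is smaller than every power of their distance to $g_0$. We also do not decide whether \eqref{star} is necessary. It fails for all simply connected products of spheres.

The proof is modeled on a short computation for left-invariant metrics. Let $X$ and $Y$ commute, and let $k(t)$ be the curvature of the associated plane along the inverse-linear variation $(\mathrm{Id}-t\Psi)^{-1}$ of a bi-invariant metric. If $X$ is regular and minimizes $\lb\Psi X,X\rb$ on its adjoint orbit, then the formula of~\cite[Proposition 2.1]{ST} becomes
$$k'''(0)=-3\,\frac{d^2}{ds^2}\Big|_{s=0}\lb\Psi X_s,X_s\rb\leq 0,\qquad X_s=\mathrm{Ad}_{\exp(s\Psi Y)}X.$$
A related extremal argument, with eigenvectors of $\Psi$, appears in~\cite{HT}.

In Section 1, we average the geodesic flow of an arbitrary nearby metric. This produces a function $u$ on phase space which takes the place of $\lb\Psi X,X\rb$. In Section 2, we set up an induction on the order to which $u$ and the curvature vanish along approximate flats through a minimum of $u$. In Section 3, nonnegative curvature is shown to force the second fundamental form of these flats, in the direction $\mm_\alpha$, to depend only on the coordinate $\alpha$. In Section 4, we compute the second variation of $u$. A Fourier mode $e^{ic\alpha}$ of the second fundamental form contributes to the curvature with the sign of $1-c^2$, and \eqref{star} forces $c$ to be odd. Section 5 contains the proof of Theorem~\ref{deform} and the list of examples.

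\section{Averaging the geodesic flow}

In this section, we fix notation and put the energy of a nearby metric into normal form.

A metric identifies $TM$ with $T^*M$. Let $\pi$ be the projection to $M$, and $v$ the tautological section of $\pi^*TM$. A tangent vector $B$ of $T^*M$ is determined by $\pi_*B$ and $\nabla_Bv$, and the canonical symplectic form is
$$\omega(B,B')=\lb\pi_*B,\nabla_{B'}v\rb-\lb\pi_*B',\nabla_Bv\rb.$$
We write $W^\hor$ and $W^\ver$ for the horizontal and vertical lifts of a section $W$ of $\pi^*TM$. The Hamiltonian field of a function $F$ is defined by $\omega(\xi_F,\cdot)=dF$. The energy $\cE=|v|^2/2$ has the Hamiltonian field $\xi=v^\hor$, and
\begin{equation}\label{brackets}
[\xi,W^\hor]=(\nabla_\xi W)^\hor+(R_vW)^\ver,\qquad [\xi,W^\ver]=-W^\hor+(\nabla_\xi W)^\ver.
\end{equation}

Now consider $g_0$. Choose a Diophantine vector $X\in\ma$, so that $|\kappa(X)|\geq c|\kappa|^{-\tau}$ for all nonzero weights $\kappa$ of $T$. In particular, $X$ is regular. Let $U\subset T^*M$ be the set of vectors which are conjugate, under the identity component of the isometry group, to an element $I$ of a small closed ball about $X$ in $\ma$. This defines a smooth map $I:U\to\ma$. The following facts are standard~\cite{Helgason}.

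Over $U$, we have $\pi^*TM=\ma\oplus\bigoplus_{\alpha>0}\mm_\alpha$, where $\ma$ is a trivial bundle and $v=I$. We denote the components of $W$ by $W_0$ and $W_\alpha$. For $H,H'\in\ma$,
\begin{equation}\label{model}
R(H,H')=0,\qquad R(W,H)H'=\sum_\alpha\alpha(H)\alpha(H')W_\alpha .
\end{equation}
The splitting and the constant sections of $\ma$ are parallel in all horizontal directions, and
\begin{equation}\label{dI}
dI(W^\hor)=0,\qquad dI(W^\ver)=W_0.
\end{equation}
The field $H^\#=H^\hor$ is the Hamiltonian field of $\lb I,H\rb$. These fields generate an action of $T$ on $U$, whose orbits project to maximal flats. Parallel transport around $\lambda\in\Lambda$ acts on $\mm_\alpha$ as $\cos\alpha(\lambda)=\pm1$.

We write $\partial_H$ for the covariant derivative of $g_0$ along $H^\#$, and $\cL_H$ for the Lie derivative. If $\nu=\sum\nu_iH_i$ is an $\ma$-valued function, we put $\nu^\#=\sum\nu_iH_i^\#$, $\partial_\nu=\sum\nu_i\partial_{H_i}$ and $\cL_\nu=\sum\nu_i\cL_{H_i}$. Thus
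\begin{equation}\label{frozen}
\cL_\nu B=[\nu^\#,B]+(B\nu)^\#
\end{equation}
for any vector field $B$. The geodesic field of $g_0$ is $I^\#$, so the lifts of $g_0$ satisfy
\begin{equation}\label{LI}
\cL_I(x^\hor+y^\ver)=(\partial_Ix-y+y_0)^\hor+\Big(\partial_Iy+\sum_\alpha\alpha(I)^2x_\alpha\Big)^\ver .
\end{equation}
A bar will denote the average over $T$.

Suppose that Theorem~\ref{main} fails for some integer $N\geq1$. Then there are nonnegatively curved metrics $g_j$ with $t_j=\|g_j-g_0\|_{C^j}\to0$, for which the $r$-th smallest eigenvalue of $R_v$ exceeds $jt_j^N$ for every unit vector $v$. Until the end of Section 4 we work with this sequence, and omit the index $j$.

A sequence of tensor fields is called \emph{bounded} if it is bounded in every $C^k$ norm. We write $F=O(t^b)$ if $t^{-b}F$ is bounded. For example, $g=g_0+O(t)$. Let $\cI_\ell$ be the set of finite sums of terms $t^i(I-X)^\gamma F$, where $F$ is a bounded function, $\gamma$ is a multi-index, $i\geq0$ is an integer, and $2i+|\gamma|\geq\ell$. The next statement is the classical averaging procedure~\cite{AKN}.

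\begin{prop}\label{normal}
Let $\cE$ be the energy of $g$. For every $\ell$, after shrinking $U$, there is a symplectic embedding $\Phi=\mathrm{id}+O(t)$ of $U$ in $T^*M$ such that
$$\cE\circ\Phi=\tfrac12|I|^2+tf+t\rho,$$
where $f$ is bounded and $T$-invariant, and $\rho\in\cI_\ell$.
\end{prop}

\begin{proof}
For $\ell=0$, take $\Phi=\mathrm{id}$ and $f=0$. Suppose that $F=\frac12|I|^2+tf+t\rho$ with $\rho\in\cI_\ell$. Since $X$ is Diophantine and $I$ is invariant, Fourier expansion along the orbits gives $\rho=\ov\rho+\partial_XS$ with $S\in\cI_\ell$. Let $\Phi_s$ be the flow of $t\xi_S$. Then
$$F\circ\Phi_1=F+t\xi_SF+t\int_0^1(1-s)\,\big(t\xi_S(\xi_SF)\big)\circ\Phi_s\,ds.$$
The operator $t\xi_S$ sends bounded functions into $\cI_{\ell+1}$, and composition with $\Phi_s=\mathrm{id}+O(t)$ preserves $\cI_{\ell+1}$. Also, $\xi_S(\frac12|I|^2)=-\partial_IS$, which equals $-\partial_XS$ modulo $\cI_{\ell+1}$. Hence $F\circ\Phi_1=\frac12|I|^2+t(f+\ov\rho)$ modulo $t\,\cI_{\ell+1}$.
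\end{proof}

We take $\ell=4N+2$ and pull back all structures of $g$ by $\Phi$. The bundles $(\pi\circ\Phi)^*TM$ and $\pi^*TM$ are identified by $g_0$-parallel transport along short geodesics. From now on, the symbols $\cE$, $\xi$, $\pi$, $v$, $\nabla$, $R$ and the lifts refer to $g$, unless we say otherwise. Each differs from its counterpart for $g_0$ by $O(t)$. The form $\omega$, the map $I$, the action of $T$, and the splitting into $\ma$ and the $\mm_\alpha$ are unchanged.

\section{Orders of vanishing}

In this section, we choose the vector $v$ and reduce Theorem~\ref{main} to an inductive step. Define the $T$-invariant function
$$u=\sqrt t\,|I-X|^2-tf-c_0,$$
with the constant $c_0$ chosen so that $\min_Uu=0$. Let $p_0$ be a minimum point. Comparison with the level $I=X$ shows that $|I(p_0)-X|\leq Ct^{1/4}$. We have $u=O(\sqrt t)$ and
\begin{equation}\label{split}
\cE=\varphi(I)-u+t\rho,\qquad \xi=\nu^\#-\xi_u+t\xi_\rho,
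\end{equation}
where $\varphi(I)=\frac12|I|^2+\sqrt t\,|I-X|^2-c_0$, and $\nu=I+2\sqrt t\,(I-X)$ is its gradient.

Let $E\subset\pi^*TM$ be the sum of the eigenspaces for the $r$ smallest eigenvalues of $R_v$. These eigenvalues are uniformly separated from the others, so $E$ is a smooth subbundle over $U$ which differs from $\ma$ by $O(t)$. It contains $v$. By~\eqref{dI}, for each $H\in\ma$ there is a unique section $Y_H$ of $E$ with
\begin{equation}\label{frame}
dI(Y_H^\ver)=H,
\end{equation}
and $Y_H=H+O(t)$. We will use the following expressions:
\begin{gather*}
A_H=Y_H^\hor,\qquad Z_H=\ov{A_H},\qquad V_H=A_H-Z_H,\\
w_H=\nabla_\xi Y_H,\qquad K_H=\lb R_vY_H,Y_H\rb .
\end{gather*}
The vector field $Z_H=H^\#+O(t)$ is $T$-invariant. Each of $V_H$, $w_H$, $K_H$ is $O(t)$, and $K_H\geq0$.

The field $Z_H$ need not be tangent to the orbits, so we must follow its flow as well. Let $\cA_0$ be the orbit of $p_0$. Let $\cA_{n+1}$ be the set reached from $\cA_n$ by flowing for time at most $1$ along some $Z_H$ with $|H|\leq1$. These sets are $T$-invariant. Since $Z_HI=O(t)$, we have
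\begin{equation}\label{near}
|I-X|\leq C_nt^{1/4}\quad\text{on }\cA_n .
\end{equation}
In particular, for fixed $n$ and small $t$, the set $\cA_n$ stays away from $\partial U$. We write
$$F\prec t^b$$
if for all $n$ and all $\theta>0$ we have $\sup_{\cA_n}|F|\leq C_{n,\theta}\,t^{b-\theta}$ for small $t$. If $F$ depends on $H$, the bound is required to be uniform for $|H|\leq1$.

\begin{lemma}\label{interp}
Let $F$ be a bounded tensor field on $U$, or a bounded section of $\pi^*TM$, and let $b\geq0$.
\begin{enumerate}
\item If $F\prec t^b$, then its Lie or covariant derivatives along $H^\#$ and $Z_H$ are $\prec t^b$.
\item If $F$ is a nonnegative function and $\ov F\prec t^b$, then $F\prec t^b$.
\item If $F$ is a function or a vector field and $\cL_\nu F\prec t^b$, then $F-\ov F\prec t^b$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), transport $F$ back along the flow line through a point of $\cA_n$. This gives a curve $\gamma$ on $[-1,1]$ in a fixed vector space. Its supremum norm is controlled by $\sup_{\cA_{n+1}}|F|$, and each of its derivatives is bounded. Now apply the Landau--Kolmogorov inequality
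$$|\gamma'(0)|\leq C_i\big(\|\gamma\|+\|\gamma\|^{1-1/i}\|\gamma^{(i)}\|^{1/i}\big)$$
with $i$ large.

For (2) and (3), expand $F$ on an orbit according to the weights $\kappa$ of $T$. Since $F$ is bounded, the sum of the terms with $|\kappa|>t^{-\theta}$ is smaller than every power of $t$. At most $Ct^{-r\theta}$ terms remain. In (2), each of them is at most $\ov F$ in absolute value. In (3), if $\theta$ is small and $\kappa\neq0$, then \eqref{near} gives
$$|\kappa(\nu)|\geq c\,t^{\tau\theta}-Ct^{1/4-\theta}\geq\tfrac c2\,t^{\tau\theta}.$$
Since $\theta$ can be taken arbitrarily small, both claims follow.
\end{proof}

The next two sections are devoted to the following statement.

\begin{prop}\label{step}
Let $0\leq a\leq N/2$. Suppose that for all $H$,
\begin{equation}\label{hyp}
u\prec t^{2a},\qquad K_H\prec t^{2a},\qquad w_H\prec t^a .
\end{equation}
Then \eqref{hyp} also holds with $a+\frac18$ in place of $a$.
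\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
The estimates \eqref{hyp} are trivial for $a=0$. By induction, $K_H\prec t^{N+1/4}$. So at $p_0$, the eigenvalues of $R_v$ on $E$ are $o(t^N)$, while $|v|\to|X|$. This contradicts the choice of the sequence.
\end{proof}

\section{Consequences of nonnegative curvature}

In this section and the next, we assume \eqref{hyp} and write
$$F\equiv F'\quad\text{if}\quad F-F'\prec t^{a+1/4}.$$
By \eqref{near} and the choice of $\ell$, the function $t\rho$ and its first two derivatives are $\prec t^{N+1}$. This is below every error which we keep, so we omit the terms involving $\rho$. We also drop the subscript $H$ when it is fixed.

A nonnegative function $F$ on $U$ satisfies Glaeser's inequality $|dF|^2\leq C\|F\|_{C^2}F$ away from $\partial U$. We apply it to $u=O(\sqrt t)$ and to $K=O(t)$, and use~\eqref{split}, to obtain
\begin{equation}\label{glaeser}
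du\equiv0,\qquad dK\equiv0,\qquad \xi\equiv\nu^\#.
\end{equation}
Moreover $K^2\leq CtK\prec t^{2a+1}$, so $K\equiv0$. This holds for every $H$, and $R_v$ preserves $E$. Hence
\begin{equation}\label{P}
P:=R_vY\equiv0.
\end{equation}
We will often use that a quantity which is $\prec t^a$ becomes $\equiv0$ when multiplied by one which is $\prec t^{1/4}$. In particular, an algebraic operation of $g$ applied to such a quantity may be replaced by that of $g_0$.

First we compare $A$ with its average.

\begin{lemma}\label{V}
We have $V\prec t^a$, $AI\equiv0$, $w_0\equiv0$ and $\cL_\nu V\equiv w^\hor$.
\end{lemma}

\begin{proof}
Put $L=AI$. The map $I$ is preserved by the Hamiltonian flow of the invariant function $\varphi(I)-u$. So differentiating \eqref{frame} along $\xi$ gives $dI([\xi,Y^\ver])\equiv0$. By \eqref{brackets} and \eqref{dI}, this means that
$$L\equiv dI(w^\ver)\equiv w_0 .$$
In particular, $L\prec t^a$. In the same way,
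$$\xi L\equiv dI([\xi,A])=dI(w^\hor)+dI(P^\ver)\equiv0 .$$
Thus $\cL_\nu L\equiv0$, and $L\equiv\ov L$ by Lemma~\ref{interp}(3).

Next, $A\nu=(1+2\sqrt t)L\equiv L$, and $[\xi_u,Z]\equiv0$ by Lemma~\ref{interp}(1). Therefore \eqref{frozen} and \eqref{split} give
$$\cL_\nu V=\cL_\nu A\equiv[\xi,A]+(A\nu)^\#+[\xi_u,A]\equiv w^\hor+L^\#+[\xi_u,V].$$
Suppose that $V\prec t^b$, as is true for $b=0$. Since $\xi_u\equiv0$ and $\xi_u=O(\sqrt t)$, we have $[\xi_u,V]\prec t^{\min(a+1/4,\,b+1/2)}$. As $\ov V=0$, Lemma~\ref{interp}(3) yields $V\prec t^{\min(a,\,b+1/2)}$. After finitely many repetitions we get $V\prec t^a$, and then
$$\cL_\nu V\equiv w^\hor+L^\#.$$

Write $V=x^\hor+y^\ver$ with the lifts of $g_0$. Since $\cL_\nu V\equiv\cL_IV$, the horizontal $\ma$-component of \eqref{LI} reads
$$\partial_Ix_0\equiv w_0+L\equiv2L.$$
The left side has average zero on each orbit. Hence $L\equiv\ov L\equiv0$, and the remaining claims follow.
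\end{proof}

The next lemma is a Codazzi equation. Put
$$q=\nabla_AY,\qquad Q=R(v,Y)Y .$$
Both are $O(t)$. Decompose $q=q^E+q^\perp$ according to $E\oplus E^\perp$. For a fixed basis $H_i$ of $\ma$, we then have $q^E=\sum c_iY_{H_i}$ with $c_i=O(t)$.

\begin{lemma}\label{codazzi}
We have $Q\equiv0$ and $q^\perp\prec t^a$. If $\alpha(H)=0$, then $(\nabla_Zw)_\alpha\equiv0$.
\end{lemma}

\begin{proof}
The vertical and horizontal derivatives of $K$ are
\begin{align*}
W^\ver K&=2\lb Q,W\rb+2\lb P,\nabla_{W^\ver}Y\rb,\\
W^\hor K&=\lb(\nabla_WR)(Y,v)v,Y\rb+2\lb P,\nabla_{W^\hor}Y\rb .
\end{align*}
By the second Bianchi identity,
$$\lb(\nabla_WR)(Y,v)v,Y\rb=\lb(\nabla_YR)(Y,v)v+(\nabla_vR)(v,Y)Y,W\rb .$$
So \eqref{glaeser} and \eqref{P} imply
$$Q\equiv0,\qquad(\nabla_YR)(Y,v)v+(\nabla_vR)(v,Y)Y\equiv0 .$$
Lemma~\ref{interp}(1) now gives $\nabla_\xi Q\equiv0$ and $\nabla_ZP\equiv0$. Also $\nabla_VP\equiv0$, because $P=O(t)$ and $V\prec t^a$. Expanding $\nabla_AP+\nabla_\xi Q\equiv0$, we find
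$$R_vq+R(v,w)Y+R(v,Y)w\equiv0 .$$
We have $R_vq^E\equiv0$ by \eqref{P}. Together with \eqref{model}, this gives
$$R_vq^\perp\equiv\sum_\alpha\alpha(I)\alpha(H)w_\alpha .$$
The operator $R_v$ has a bounded inverse on $E^\perp$. Therefore $q^\perp\prec t^a$, and
\begin{equation}\label{q}
(q^\perp)_\alpha\equiv\frac{\alpha(H)}{\alpha(I)}\,w_\alpha .
\end{equation}

Commuting derivatives and using \eqref{brackets}, we get
$$\nabla_Aw-\nabla_\xi q=-Q-\nabla_{w^\hor}Y-\nabla_{P^\ver}Y\equiv0,$$
since the horizontal derivatives of $Y$ are $O(t)$. The $E^\perp$-component of $\nabla_\xi q^E$ is that of $\sum c_iw_{H_i}$, which is $\equiv0$. Thus the $E^\perp$-component of $\nabla_Aw-\nabla_\xi q^\perp$ is $\equiv0$.

Now $\nabla_Aw\equiv\nabla_Zw$, because $w=O(t)$. Both $\nabla_Zw$ and $\nabla_\xi q^\perp$ are $\prec t^a$ by Lemma~\ref{interp}(1). We may therefore replace $E^\perp$ by $\bigoplus\mm_\alpha$, and conclude that
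$$(\nabla_Zw)_\alpha\equiv(\nabla_\xi q^\perp)_\alpha\equiv\partial_I\big((q^\perp)_\alpha\big).$$
If $\alpha(H)=0$, the right side is $\equiv0$ by \eqref{q} and Lemma~\ref{interp}(1).
\end{proof}

Since $\alpha(\Lambda)\subset\pi\Z$, the group $\Lambda_\alpha=\Lambda\cap\ker\alpha$ is a lattice in $\ker\alpha$. The torus $T_\alpha=\ker\alpha/\Lambda_\alpha$ acts on the bundle $\mm_\alpha$ by parallel transport.

\begin{prop}\label{onevariable}
For every $H\in\ma$ and every root $\alpha$, the section $(w_H)_\alpha$ is $\equiv$ its average over $T_\alpha$.
\end{prop}

\begin{proof}
Fix $\alpha$ and abbreviate $\sigma_H=(w_H)_\alpha$. The compact group $\ma/2\Lambda$ acts on $\mm_\alpha$. By averaging, we obtain an invariant connection $D$ on $\mm_\alpha$, independent of $t$, with $D_{H^\#}=\partial_H$.

Let $H\in\Lambda_\alpha$, and put $B=Z_H-H^\#=O(t)$. By Lemma~\ref{codazzi},
$$\partial_H\sigma_H\equiv-D_B\sigma_H.$$
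The operators $\partial_H$ and $D_B$ commute, because $B$ is invariant. Both preserve the relation $\equiv$ among bounded sections, by Lemma~\ref{interp}(1). So for every $i$,
$$\partial_H^i\sigma_H\equiv(-D_B)^i\sigma_H=O(t^i).$$
For large $i$, this shows that $\partial_H^i\sigma_H\equiv0$. Sections of $\mm_\alpha$ are periodic along the flow of $H^\#$, and the first derivative of a periodic function is bounded in terms of any higher one. Hence $\partial_H\sigma_H\equiv0$.

Polarization gives $\partial_H\sigma_{H'}+\partial_{H'}\sigma_H\equiv0$ for $H,H'\in\Lambda_\alpha$. Then
$$\partial_H^2\sigma_{H'}\equiv-\partial_{H'}\partial_H\sigma_H\equiv0,$$
and periodicity gives $\partial_H\sigma_{H'}\equiv0$. This proves the proposition for all elements of $\ker\alpha$.

Finally, $v=\sum b_iY_{H_i}$, where $\sum b_iH_i=dI(v^\ver)=I+O(t)$. Since $\nabla_\xi v=0$, the vector $\sum b_iw_{H_i}$ lies in $E$. With \eqref{near}, this gives $\sigma_X\equiv0$. The proof is complete, because $\ma=\ker\alpha\oplus\R X$.
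\end{proof}

\section{The second variation}

In this section, we prove Proposition~\ref{step}. We write
$$F\approx F'\quad\text{if}\quad F-F'\prec t^{2a+1/4}.$$
As before, $V=x^\hor+y^\ver$ with the lifts of $g_0$. Inner products of sections of $\mm_\alpha$ are also taken with $g_0$.

\begin{prop}\label{second}
For every $H\in\ma$,
$$Z^2u+\ov K+\sum_\alpha\ov{\lb y_\alpha,w_\alpha\rb}\approx0 .$$
\end{prop}

\begin{proof}
We first replace $Z$ by $A$. We have
$$A^2u-Z^2u=V(Zu)+Z(Vu)+V(Vu).$$
The first term equals $(\cL_Zdu)(V)$, where $\cL_Z$ is the Lie derivative along $Z$. It is $\approx0$ by \eqref{glaeser} and Lemmas~\ref{interp}(1) and~\ref{V}. The second is $\approx0$ because $Vu\approx0$. For an auxiliary connection on $U$, the third equals $\nabla^2u(V,V)+du(\nabla_VV)$, which is $\approx0$ because $u=O(\sqrt t)$ and $du\equiv0$.

Let $I_i$ and $\nu_i$ be the components of $I$ and $\nu$ in an orthonormal basis of $\ma$. Since $A$ is horizontal, $A\cE=0$. So \eqref{split} and Lemma~\ref{V} give
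\begin{equation}\label{A2}
Z^2u\approx A^2u\approx(1+2\sqrt t)|AI|^2+\sum\nu_iA^2I_i\approx\sum\nu_iA^2I_i .
\end{equation}

Define the one-form $\beta=(\cL_A\omega)(\cdot,A)$, where $\cL_A$ is the Lie derivative along $A$. For any function $F$, differentiating $AF=\omega(\xi_F,A)$ along $A$ gives $A^2F=\beta(\xi_F)+\omega(A,[\xi_F,A])$. Therefore
\begin{equation}\label{A2I}
\sum\nu_iA^2I_i=\beta(\nu^\#)+\omega(A,\cL_\nu A)\approx\beta(\xi)+\beta(\xi_u)+\omega(A,\cL_\nu V).
\end{equation}
The form $\eta=\omega(A,\cdot)$ is given by $\eta(B)=\lb Y,\nabla_Bv\rb$, and $\beta=-\cL_A\eta=-d\eta(A,\cdot)$. Since $\nabla_Av=0$, we obtain
$$\beta(B)=-\lb q,\nabla_Bv\rb-\lb Q,\pi_*B\rb .$$
Thus $\beta(\xi)=-K$, and
$$\beta(\xi_u)=du(q^\hor)-\lb Q,\pi_*\xi_u\rb=\sum c_iA_{H_i}u+du\big((q^\perp)^\hor\big)-\lb Q,\pi_*\xi_u\rb .$$
Here $c_i=O(t)$ and $A_{H_i}u=Z_{H_i}u+V_{H_i}u\prec t^{2a}$. The last two terms are $\approx0$ by Lemma~\ref{codazzi} and \eqref{glaeser}. Hence $\beta(\xi_u)\approx0$.

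It remains to average \eqref{A2} and \eqref{A2I} over $T$. The function $Z^2u$ is invariant. The term $\omega(Z,\cL_\nu V)=\cL_\nu\big(\omega(Z,V)\big)$ has average zero. Finally, Lemma~\ref{V} gives
$$\omega(V,\cL_\nu V)\approx\omega(V,w^\hor)\approx-\sum_\alpha\lb y_\alpha,w_\alpha\rb .\qedhere$$
\end{proof}

So far we have not used \eqref{star}. It determines the sign of the last term in Proposition~\ref{second}.

\begin{lemma}\label{sign}
For every $H$ and $\alpha$, there is a bounded section $z_\alpha$ of $\mm_\alpha$ and a function $F_\alpha\approx0$ such that
$$w_\alpha\equiv-\alpha(I)^{-2}\partial_I^2z_\alpha-z_\alpha,\qquad\ov{\lb y_\alpha,w_\alpha\rb}\geq8\,\ov{|z_\alpha|^2}+F_\alpha .$$
\end{lemma}

\begin{proof}
By Lemma~\ref{V} and \eqref{LI},
$$\partial_Ix_\alpha-y_\alpha\equiv w_\alpha,\qquad\partial_Iy_\alpha+\alpha(I)^2x_\alpha\equiv0 .$$
Differentiate the second relation, using Lemma~\ref{interp}(1), and substitute the first. This gives
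\begin{equation}\label{ode}
\alpha(I)^{-2}\partial_I^2y_\alpha+y_\alpha\equiv-w_\alpha .
\end{equation}
Let $\tilde y$ and $\tilde w$ be the averages of $y_\alpha$ and $w_\alpha$ over $T_\alpha$. Parametrize an orbit by $\ma$, and trivialize $\mm_\alpha$ over $\ma$ by parallel transport. Then $\tilde y$ and $\tilde w$ become functions of the single coordinate $s=\alpha$. Denoting $d/ds$ by a dot, we get from \eqref{ode} and Proposition~\ref{onevariable} that
$$\ddot{\tilde y}+\tilde y\equiv-\tilde w\equiv-w_\alpha .$$

By \eqref{star}, there is $\lambda\in\Lambda$ with $\alpha(\lambda)=\pi$. Its holonomy on $\mm_\alpha$ is $-1$, so $\tilde y(s+\pi)=-\tilde y(s)$. Hence
$$\tilde y=\sum_{c\text{ odd}}\tilde y_ce^{ics}.$$
Let $z_\alpha$ be the sum of the terms with $|c|\geq3$. It is obtained from $y_\alpha$ by Fourier projections for the action of $\ma/2\Lambda$, so it is a bounded section over $U$. The terms with $c=\pm1$ are annihilated by $d^2/ds^2+1$, which proves the first claim. Since $y\prec t^a$, we also have
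$$\ov{\lb y_\alpha,w_\alpha\rb}\approx\ov{\lb y_\alpha,\tilde w\rb}=\ov{\lb\tilde y,\tilde w\rb}\approx\sum_{c\text{ odd}}(c^2-1)|\tilde y_c|^2\geq8\,\ov{|z_\alpha|^2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{step}]
By Proposition~\ref{second} and Lemma~\ref{sign},
\begin{equation}\label{key}
Z_H^2u+\ov{K_H}+8\sum_\alpha\ov{|z_\alpha|^2}\leq F_H,\qquad F_H\prec t^{2a+1/4}.
\end{equation}
The second and third terms are nonnegative, so $Z_H^2u\leq F_H$. Let $|H|\leq1$, and let $\psi_s$ be the flow of $Z_H$. Since $u\geq0$, we have for $p\in\cA_n$ and $|s|\leq1$:
$$u(\psi_sp)\leq u(\psi_sp)+u(\psi_{-s}p)\leq2u(p)+\sup_{\cA_{n+1}}|F_H| .$$
The function $u$ vanishes on $\cA_0$. Induction on $n$ therefore shows that $u\prec t^{2a+1/4}$.

Lemma~\ref{interp}(1) now gives $Z_H^2u\prec t^{2a+1/4}$. Returning to \eqref{key} and applying Lemma~\ref{interp}(2), we obtain $K_H\prec t^{2a+1/4}$ and $z_\alpha\prec t^{a+1/8}$. Hence $w_\alpha\prec t^{a+1/8}$, by Lemmas~\ref{sign} and~\ref{interp}(1). Finally, $w_0\equiv0$ by Lemma~\ref{V}.
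\end{proof}

When \eqref{star} fails, as it does for $S^2\times S^2$, the frequency $c=0$ is allowed for some root. This is the only frequency for which $c^2-1<0$, and it is the only point at which the proof breaks down.

\section{Deformations and examples}

In this section, we deduce Theorem~\ref{deform} and justify the list in the introduction.

\begin{proof}[Proof of Theorem~\ref{deform}]
For part (2), there is nothing to prove at those $t$ for which $g_t$ has some negative curvature. At the others, Theorem~\ref{main} applies, with $\|g_t-g_0\|_{C^k}\leq C|t|$. Since $r\geq2$, one of the $r$ small eigenvalues belongs to an eigenvector orthogonal to $v$, and is thus a sectional curvature.

For part (1), let $\mu(s)$ be the minimum, over all unit vectors of $g_s$, of the $r$-th smallest eigenvalue of $R_v$. Let $S$ be the set of parameters for which $g_s$ has nonnegative curvature and $\mu(s)>0$. Since $M$ is compact, $\mu$ and $S$ are subanalytic. Suppose that $0$ is in the closure of $S$. By the curve selection lemma, there is an analytic curve $s(t)$ with $s(0)=0$ and $s(t)\in S$ for small $t>0$. A positive bounded subanalytic function of $t>0$ is at least $ct^n$ near $0$, for some $c>0$ and some integer $n$; see~\cite{BM} for both facts. So $\mu(s(t))\geq ct^n$, which contradicts Theorem~\ref{main} with $N=n+1$.
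\end{proof}

\begin{prop}
A compact simply connected symmetric space satisfies \eqref{star} if and only if none of its irreducible factors has a restricted root system of type $C_n$ or $BC_n$, $n\geq1$. Here $C_1=A_1$ and $C_2=B_2$.
\end{prop}

\begin{proof}
The lattice $\Lambda$ is generated by the vectors $2\pi\alpha'/|\alpha'|^2$, where $\alpha'$ runs over the roots~\cite[Chapter VII]{Helgason}. So $\alpha(\Lambda)/\pi$ is generated by the Cartan integers $2\lb\alpha,\alpha'\rb/|\alpha'|^2$. One of them is $2$, so $\alpha$ takes the value $\pi$ exactly when one of them is odd. By the classification of root systems, they are all even only when $\alpha$ is a longest root of a component of type $C_n$ or $BC_n$.
\end{proof}

By the tables in~\cite[Chapter X]{Helgason}, the excluded factors are the spheres, the Hermitian symmetric spaces, the groups $Sp(n)$, the quaternionic Grassmannians and the Cayley plane. The others are those listed in the introduction.

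Passing to a quotient enlarges $\Lambda$, and can make \eqref{star} true. For $SO(n)$, in the usual coordinates, $\Lambda=2\pi\Z^{\lfloor n/2\rfloor}$, and the positive roots are $(e_i\pm e_j)/2$, together with $e_i/2$ when $n$ is odd. Thus Theorems~\ref{deform} and~\ref{main} apply to $SO(4)$ and $SO(5)$, although \eqref{star} fails for their double covers $S^3\times S^3$ and $Sp(2)$.

\bibliographystyle{amsplain}

\begin{thebibliography}{99}
\bibitem{AKN} V.I. Arnold, V.V. Kozlov, A.I. Neishtadt, \emph{Mathematical aspects of classical and celestial mechanics}, third edition, Springer, 2006.
\bibitem{BM} E. Bierstone, P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES \textbf{67} (1988), 5--42.
\bibitem{BDS} J.-P. Bourguignon, A. Deschamps, P. Sentenac, \emph{Conjecture de H. Hopf sur les produits de vari\'et\'es}, Ann. Sci. \'Ecole Norm. Sup. \textbf{5} (1972), 277--302.
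\bibitem{BH} S. Brendle, P.K. Hung, \emph{A metric on $S^2\times S^2$ with positive sectional curvature}, arXiv:2608.19068.
\bibitem{BQ} D. Burago, H. Qiu, \emph{Rigidity and positive curvature near product metrics on $S^2\times S^2$}, arXiv:2612.00394.
\bibitem{Cheeger} J. Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J. Differential Geom. \textbf{8} (1973), 623--628.
\bibitem{GFL1} S. Guo, E.X. Fang, J. Lu, \emph{A metric with positive sectional curvature on $S^2\times S^3$}, arXiv:2608.22133.
\bibitem{GFL2} S. Guo, E.X. Fang, J. Lu, \emph{A metric with positive sectional curvature on $S^3\times S^3$}, arXiv:2609.11980.
\bibitem{Helgason} S. Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.
\bibitem{HT} J. Huizenga, K. Tapp, \emph{Invariant metrics with nonnegative curvature on $SO(4)$ and other Lie groups}, Michigan Math. J. \textbf{55} (2007), 609--630.
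\bibitem{ST} L. Schwachh\"ofer, K. Tapp, \emph{Homogeneous metrics with nonnegative curvature}, arXiv:0804.3729.
\bibitem{Strake} M. Strake, \emph{Curvature increasing metric variations}, Math. Ann. \textbf{276} (1987), 633--641.
\bibitem{Wallach} N. Wallach, \emph{Compact homogeneous Riemannian manifolds with strictly positive curvature}, Ann. of Math. \textbf{96} (1972), 277--295.
\bibitem{Z} W. Ziller, \emph{Examples of Riemannian manifolds with non-negative sectional curvature}, Surv. Differ. Geom. 11, International Press, 2007.
\end{thebibliography}

\end{document}
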